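\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[title]{appendix}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}

\title{Null controllability of the heat equation by one moving point:\\ the Gevrey threshold $d/2$ via modal decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat equation in a bounded smooth domain of $\R^d$, $d\ge2$, controlled by one Dirac mass that travels along a prescribed path. We prove that a path of Gevrey class $s$ giving null controllability on every time interval exists if and only if $s>d/2$. Above this threshold, almost every realization of an explicit Gaussian perturbation of any given path works, and the controls are smooth. Below it, no finite family of moving points works in any time. For $d/2<s\le d$, the best control cost in a short time $\tau$ is $\exp(\tau^{-(d+2)/(2s-d)+o(1)})$. The proof uses a quantitative modal decomposition in which the nodes of the Vandermonde matrices are positions of the actuator.
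\end{abstract}

{\bf Keywords.} Modal decomposition, moving point actuator, null controllability, Gevrey classes, control cost
\vskip 5pt
{\bf AMS subject classifications.} 35K05, 93B05, 93B07, 93C20

\section{Introduction}
\subsection{Motivation}
\noindent\textit{Pointwise and mobile control.} A point source with adjustable intensity is one of the simplest actuators for a diffusion process \cite{Li}. On an interval, a fixed source can give null controllability, depending on the arithmetic of its position \cite{Do}. In dimension $d\ge2$ it never does. Indeed, the Dirichlet eigenvalues satisfy $\sum\lambda_j^{-1}=\infty$, so by M\"untz's theorem the moment problem of \cite{FR} cannot be solved. The known positive results for fixed control sets use infinitely many points: open sets \cite{LR}, sets of positive measure \cite{AEWZ} (see \cite{WZ} for bounded potentials), and sets of Hausdorff dimension larger than $d-1$ or specially constructed thinner sets \cite{GLMO}.

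A classical remedy is to let the point move. The closest earlier work is that of Khapalov \cite{Kh1,Kh2}. He constructed, in every dimension, curves along which a point sensor gives final-state observability with outputs in $L^\infty$. These curves visit a countable set of selected points and, as far as we know, come with no bound on their speed. Castro and Zuazua \cite{CZ} treated regular oscillating points and manifolds, and obtained approximate controllability. Azmi, Kunisch and Rodrigues \cite{AKR} proved exponential stabilizability with one moving actuator of positive volume. To our knowledge, these works and the later literature leave the following problem open.

\smallskip
\noindent\textbf{Problem.} \textit{Let $d\ge2$. Can one point actuator that moves with bounded speed steer the heat equation exactly to zero? If so, how regular can its path be, and what is the cost?}
\smallskip

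\noindent\textit{Quantitative modal decomposition.} Our starting point is a recent paper of Xiang, Xiao and Zhang \cite{XXZ} on boundary stabilization in one dimension. They control the modes below a frequency $\lambda$ by inverting Vandermonde and Cauchy matrices explicitly. This reduces the low-frequency cost to products of distances between nodes, which are eigenvalues and assigned poles, and gives the bound $e^{\mathcal O(\sqrt\lambda\ln\lambda)}$. Since this is $e^{o(\lambda)}$, a time iteration as in \cite{LR,CN} yields null controllability.

In dimension $d$ there are about $\lambda^{d/2}$ low eigenvalues, and the same count gives no bound of the form $e^{o(\lambda)}$. We keep the reduction to products of distances but change the nodes. Ours are \textit{positions of the actuator}. They form tensor grids with only about $\sqrt\lambda$ nodes on each axis.
\medskip

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with smooth boundary, and let $T>0$. Given an interval $I=[t_0,t_1]\subset[0,T]$ and a continuous path $\gamma:I\to\Omega$, consider
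\begin{equation}\label{sys}
\left\{\begin{array}{ll}
y_t-\Delta y=v(t)\,\delta_{\gamma(t)}&\text{in }(t_0,t_1)\times\Omega,\\[1mm]
y=0&\text{on }(t_0,t_1)\times\partial\Omega,\\[1mm]
y(t_0)=y_0.
\end{array}\right.
\end{equation}
The control $v$ is scalar. Let $(\lambda_j,e_j)_{j\ge1}$ be the orthonormal Dirichlet eigenpairs of $-\Delta$, and let $\cH\supset L^2(\Omega)$ be the Hilbert space with norm $\|y\|_\cH^2=\sum_j\lambda_j^{-d}\langle y,e_j\rangle^2$. Dirac masses are bounded in $\cH$, by \eqref{sup} below. Hence, for $y_0\in\cH$ and $v\in L^1(I)$, Duhamel's formula defines a solution $y\in C(I;\cH)$.

We also allow $m$ actuators, that is, a source $\sum_{i=1}^mv_i(t)\delta_{\gamma^i(t)}$. The system is \textit{null controllable on $I$} if every $y_0\in L^2(\Omega)$ can be steered to $y(t_1)=0$ by controls in $L^1(I)$. The \textit{cost} $\cC(I)\in[0,\infty]$ is the infimum of the constants $C$ for which this is always possible with $\sum_i\|v_i\|_{L^1(I)}\le C\|y_0\|_{L^2(\Omega)}$.

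\subsection{Main result}
For $s\ge1$, a smooth path belongs to the Gevrey class $G^s$ if, for some $B>0$,
\begin{equation}\label{gev}
\sup_{[0,T]}|\gamma^{(n)}|\le B^n\,n!^s,\qquad\forall n\ge1.
\end{equation}
Thus $G^1$ is the class of analytic paths. Let $\zeta_k\in\mathbb C^d$, $k\ge1$, be random vectors whose real and imaginary components are all independent standard Gaussians. Set
\begin{equation}\label{xi}
\xi(t)=\operatorname{Re}\sum_{k\ge1}e^{-k^{1/s}}\zeta_k\,e^{ikt}.
\end{equation}
Almost surely $\xi\in G^s$; see Appendix \ref{appB}.

\begin{theorem}[Null controllability along almost every path]\label{main}
Let $s>d/2$ and $\varepsilon>0$, and let $\gamma_*:[0,T]\to\R^d$ be H\"older continuous. Almost surely, the path $\gamma=\gamma_*+\varepsilon\xi$ has the following property. For every compact set $\cK\subset\Omega$ and every
\[
p>\frac{d+2}{2\min\{s,d\}-d},
\]
there is $C>0$ such that, for every interval $I=[t_0,t_1]\subset[0,T]$ with $\gamma(I)\subset\cK$ and every $y_0\in\cH$, some $v\in C^\infty(I)$ steers \eqref{sys} to $y(t_1)=0$ and satisfies
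\begin{equation}\label{cost}
\|v\|_{L^\infty(I)}\le e^{C|I|^{-p}}\|y_0\|_\cH.
\end{equation}
\end{theorem}

\begin{theorem}[Obstructions for regular paths]\label{neg}
Let $s\ge1$, and let $\gamma^1,\dots,\gamma^m:[0,T]\to\Omega$ be any paths of class $G^s$. There are $\tau_0,c>0$ such that the following hold for intervals $I\subset[0,T]$.

\noindent\textup{(i)} If $s<d/2$, the system is not null controllable on any $I$.

\noindent\textup{(ii)} If $s=d/2$, it is not null controllable on any $I$ with $|I|\le\tau_0$.

\noindent\textup{(iii)} If $d/2<s<d+1$ and $|I|\le\tau_0$, then $\cC(I)\ge\exp\big(c|I|^{-\frac{d+2}{2s-d}}\big)$.
\end{theorem}

The proof of Theorem \ref{main} has to overcome two difficulties that do not arise in \cite{XXZ}.
\begin{itemize}
\item[1.] A $G^s$ path can oscillate at frequency $P$ only with amplitude about $e^{-P^{1/s}}$. Scanning one grid at one scale is then too expensive to reach $s=d/2$. We use nested clusters of nodes, in which faster oscillations resolve smaller clusters.
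\item[2.] The actuator occupies one node at a time, and the solution evolves while the grid is scanned. There is no time to compensate by revisiting each node a polynomial number of times. We use a determinant argument to show that random visits lose only logarithmic factors.
\end{itemize}

\begin{remark}
We comment on the scope of these results.
\begin{itemize}
\item[1.] The law of $\xi$ does not depend on $\Omega$. Taking $\gamma_*$ constant, the actuator can be confined to an arbitrarily small ball.
\item[2.] The path is drawn once and then serves for all data and all intervals. The controls are open-loop and use knowledge of the path.
\item[3.] Two questions are not settled here: whether a path of class exactly $G^{d/2}$ can work on a long interval, and what the best cost exponent is when $s>d$.
\end{itemize}
\end{remark}

Together, the two theorems determine the threshold and the cost.

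\begin{corollary}[Sharp threshold and sharp cost]\label{cor}
Let $s\ge1$. There is a path $\gamma:[0,T]\to\Omega$ of class $G^s$ for which \eqref{sys} is null controllable on every subinterval of $[0,T]$ if and only if $s>d/2$. In that case, every $G^s$ path in $\Omega$ is a $C^\infty$ limit of such paths. If $d/2<s\le d$, these paths can be chosen so that
\begin{equation}\label{sharp}
\lim_{|I|\to0}\frac{\ln\ln\cC(I)}{\ln(1/|I|)}=\frac{d+2}{2s-d},
\end{equation}
and no $G^s$ path has a smaller exponent.
\end{corollary}

\noindent\textbf{Organization of the paper.} Section \ref{design} sets up the modal decomposition and splits the path into scales. Section \ref{low} contains the low-frequency estimates, and Section \ref{proof} derives Theorem \ref{main} from them. Theorem \ref{neg} and Corollary \ref{cor} are proved in the appendices.
\medskip

\noindent\textbf{Notation.} We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $|\cdot|_\infty$ for the maximum norm on $\mathbb C^d$. We set $E_\lambda=\operatorname{span}\{e_j:\lambda_j\le\lambda\}$ and denote by $\Pi_\lambda$ the spectral projection onto $E_\lambda$. Intervals are compact and have positive length. The constant $C$ may change from line to line, and never depends on the frequency cutoff.

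\section{Control design}\label{design}
The modes $y_j=\langle y,e_j\rangle$ satisfy $y_j'=-\lambda_jy_j+v(t)e_j(\gamma(t))$. Hence, for $f\in E_\lambda$ and $\varphi(t)=e^{(t_1-t)\Delta}f$,
\begin{equation}\label{dual}
\langle y(t_1),f\rangle=\langle y_0,\varphi(t_0)\rangle+\int_{t_0}^{t_1}v(t)\,\varphi(t,\gamma(t))\,dt.
\end{equation}
To control the low modes, we must therefore bound $f$ by the values of $\varphi$ on the path.

We use the following known facts, valid for $\lambda\ge\lambda_1$. Weyl's law gives
\begin{equation}\label{weyl}
C^{-1}\lambda^{d/2}\le\dim E_\lambda\le C\lambda^{d/2}.
\end{equation}
The Dirichlet heat kernel is at most $(4\pi t)^{-d/2}$. Taking $t=1/\lambda$ gives $\sum_{\lambda_j\le\lambda}e_j(x)^2\le C\lambda^{d/2}$, and so
\begin{equation}\label{sup}
\|f\|_{L^\infty(\Omega)}\le C\lambda^{d/4}\|f\|\quad(f\in E_\lambda),\qquad\sup_{x\in\Omega}\|\delta_x\|_\cH<\infty.
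\end{equation}
Finally, for every nonempty open set $\omega\subset\Omega$, the spectral inequality \cite{LR,LZ,JL} provides $C=C(\Omega,\omega)$ such that
\begin{equation}\label{spec}
\|f\|\le e^{C\sqrt\lambda}\|f\|_{L^2(\omega)},\qquad\forall f\in E_\lambda.
\end{equation}

\begin{lemma}\label{holo}
For every compact set $\cK\subset\Omega$ there are $R\in(0,1)$ and $C>0$ with the following property. For $x\in\cK$, the cube $x+[-R,R]^d$ lies in $\Omega$. Moreover, every $f\in E_\lambda$, with real or complex coefficients, extends holomorphically to a neighborhood of the polydisc $\{|z-x|_\infty\le R\}$, and $|f|\le e^{C\sqrt\lambda}\|f\|$ on this polydisc.
\end{lemma}
\begin{proof}
If $f=\sum f_je_j$, then $U(x,r)=\sum f_j\cosh(\sqrt{\lambda_j}\,r)e_j(x)$ is harmonic in $\Omega\times\R$. Its norm in $L^2(\Omega\times(-1,1))$ is at most $2e^{\sqrt\lambda}\|f\|$. Interior estimates for harmonic functions give $|\partial^\alpha f(x)|\le C^{|\alpha|+1}\alpha!\,e^{\sqrt\lambda}\|f\|$ on $\cK$. It remains to sum the Taylor series.
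\end{proof}

\noindent\textbf{Selection of the parameters.} In Sections \ref{design}--\ref{proof} we assume $s>d/2$ and put
\[
\sigma=\min\{s,d\},\qquad\beta_*=\frac{2\sigma-d}{\sigma+1}\in(0,1).
\]
Fix $\beta\in(0,\beta_*)$ and an integer $L\ge2$, the number of scales. The large parameter is an integer $\mu$. In this section and the next,
\begin{equation}\label{par}
\begin{gathered}
\lambda=\mu^{2L-2},\quad\Lambda=\mu^{(2-\beta)L},\quad\kappa=\lceil\ln^2\mu\rceil,\quad M=\mu\kappa^{L+1},\quad Q=\kappa^2M^d,\\
n_\ell=\mu^{L-\ell},\qquad h_\ell=e^{-\Lambda/n_\ell},\qquad P_\ell=\lceil\mu^{\beta L}\rceil\,Q^\ell\qquad(0\le\ell\le L).
\end{gathered}
\end{equation}
Scale $\ell$ has frequency $P_\ell$ and amplitude $h_\ell$. All estimates below are meant for $\mu$ large, depending on the fixed quantities. We will often use that
\begin{equation}\label{rel}
\kappa=\mu^{o(1)},\qquad\Lambda/\mu^L=\mu^{(1-\beta)L},\qquad h_{\ell+1}=h_\ell^\mu,\qquad h_1\le e^{-\mu}.
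\end{equation}

\noindent\textbf{Selection of the sampling times.} A \textit{window} is an interval $[t_*,t^*]\subset[0,T]$ of length $2\pi/P_0$. Its set of sampling times is
\[
\cS=\{t_*+2\pi j/P_L:\ 0\le j<Q^L\}\subset[t_*,t^*].
\]
A \textit{comb of level $\ell$} is the subset of $\cS$ in which $j$ runs through one residue class modulo $Q^{L-\ell}$. It has $Q^\ell$ points, with spacing $2\pi/P_\ell$. A comb of level $0$ is a single time, and the only comb of level $L$ is $\cS$. For $\ell\ge1$, each comb of level $\ell$ is the disjoint union of $Q$ combs of level $\ell-1$.

\begin{lemma}\label{split}
For large $\mu$, the path $\gamma=\gamma_*+\varepsilon\xi$ has the same law as $\gamma_0+\sum_{\ell=1}^Lh_\ell\eta_\ell$, where $\gamma_0,\eta_1,\dots,\eta_L$ are independent random paths with the following property. On each comb $\cT$ of level $\ell\ge1$, the vectors $\eta_\ell(t)$, $t\in\cT$, are independent standard Gaussians in $\R^d$.
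\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{room}
\varepsilon e^{-k^{1/s}}\ge h_\ell\qquad\text{for }P_\ell\le k<2P_\ell,\quad1\le\ell\le L.
\end{equation}
We have $k^{1/s}\le(2P_\ell)^{1/\sigma}=\mu^{(\beta L+d\ell)/\sigma+o(1)}$ and $\ln(1/h_\ell)=\mu^{(1-\beta)L+\ell}$. So it suffices that
\[
(1-\beta)L+\ell-\frac{\beta L+d\ell}{\sigma}>0.
\]
For $\ell=L$ this is the inequality $\beta<\beta_*$. The left side is nonincreasing in $\ell$ because $\sigma\le d$. This proves \eqref{room}.

Let $(\zeta_k')$ and $(\zeta_k'')$ be independent copies of $(\zeta_k)$, and set
\[
\eta_\ell(t)=P_\ell^{-1/2}\operatorname{Re}\sum_{P_\ell\le k<2P_\ell}\zeta_k'e^{ikt}.
\]
The $L$ frequency bands are disjoint. For $k$ in the $\ell$-th band, \eqref{room} shows that $\varepsilon e^{-k^{1/s}}\zeta_k$ has the law of $h_\ell P_\ell^{-1/2}\zeta_k'+b_k\zeta_k''$ for some $b_k\ge0$. Outside the bands put $b_k=\varepsilon e^{-k^{1/s}}$. Then $\gamma_0=\gamma_*+\operatorname{Re}\sum_kb_k\zeta_k''e^{ikt}$ gives the decomposition.

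The covariance of $\eta_\ell(t)$ and $\eta_\ell(t')$ is the identity matrix times $P_\ell^{-1}\sum_{P_\ell\le k<2P_\ell}\cos k(t-t')$. This factor is $1$ for $t=t'$. It vanishes for $t-t'=2\pi j/P_\ell$ with $0<|j|<P_\ell$, and hence for distinct points of a comb of level $\ell$.
\end{proof}

We write $\gamma_\ell=\gamma_0+\sum_{i=1}^\ell h_i\eta_i$, and we identify $\gamma$ with $\gamma_L$.

\section{Quantitative low-frequency estimates}\label{low}
\subsection{Strategy}
Fix a window. For $f\in E_\lambda$, let $\varphi(t)=e^{(t^*-t)\Delta}f$. Since $2\pi\lambda/P_0\le2\pi\mu^{-2}\Lambda\le\Lambda$,
\begin{equation}\label{decay}
e^{-\Lambda}\|f\|\le\|\varphi(t)\|\le\|f\|,\qquad t\in[t_*,t^*].
\end{equation}
Introduce the grids
\[
Z_\ell=\{jh_{\ell+1}/n_\ell:\ 0\le j<n_\ell\}^d\quad(0\le\ell<L),\qquad Z_L=\{0\}.
\]
We will show by induction on $\ell$ that $f$ is controlled by the values of $\varphi$ on the grids $\gamma_\ell(t)+Z_\ell$, where $t$ runs through any one comb of level $\ell$. At level $0$ this means one time and a large grid. At level $L$ it means many times and a single point, which lies on the path. Each step trades nodes for times, using the two lemmas below.

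\subsection{Quantitative estimate of the interpolation operator}
As in \cite{XXZ}, the inverse of a Vandermonde matrix is estimated through products of distances between nodes \cite{Ga}. We combine this with Hermite's remainder formula. The point is that the remainder does not deteriorate when the nodes cluster.

\begin{lemma}\label{vdm}
Let $0<\rho\le R/8$. Let $g$ be holomorphic near the polydisc $\{|z|_\infty\le R\}$, with $|g|\le B$ on it. Let $Y_1,\dots,Y_d\subset[-\rho,\rho]$ have $n$ points each, and suppose that
\[
\prod_{a'\in Y_i\setminus\{a\}}\frac{2\rho}{|a-a'|}\le\Gamma,\qquad\forall a\in Y_i,\quad1\le i\le d.
\]
Then
\begin{equation}\label{vdm-est}
\max_{[-\rho,\rho]^d}|g|\le(n\Gamma)^d\max_{Y_1\times\dots\times Y_d}|g|+4^d\Big(\frac{4\rho}R\Big)^nB.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal Ig$ be the tensor Lagrange interpolant of $g$. Each one-dimensional Lagrange polynomial is bounded by $\Gamma$ on $[-\rho,\rho]$. So $|\mathcal Ig|$ is bounded on $[-\rho,\rho]^d$ by the first term in \eqref{vdm-est}.

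Put $q_i(x)=\prod_{a\in Y_i}(x-a)$. The interpolant of $x\mapsto(z-x)^{-1}$ on $Y_i$ is $(1-q_i(x)/q_i(z))(z-x)^{-1}$. Cauchy's formula therefore gives
\[
g(x)-\mathcal Ig(x)=\frac1{(2\pi i)^d}\oint_{|z_1|=\dots=|z_d|=R}\frac{1-\prod_{k=1}^d\big(1-q_k(x_k)/q_k(z_k)\big)}{\prod_{k=1}^d(z_k-x_k)}\,g(z)\,dz.
\]
For $x\in[-\rho,\rho]^d$ we have $|q_k(x_k)/q_k(z_k)|\le(4\rho/R)^n\le1$ and $|z_k-x_k|\ge R/2$. The numerator is thus at most $2^d(4\rho/R)^n$, and \eqref{vdm-est} follows.
\end{proof}

\subsection{Quantitative estimate under random selection}
Suppose that in each of $Q$ trials a full menu of measurements would determine $f$, but only one item of the menu is read. The menus may differ from trial to trial. Step 1 of the next proof adapts the classical analysis of the greedy algorithm for submodular functions \cite{NWF} to the function $\ln\det$.

\begin{lemma}\label{select}
Let $V$ be a Euclidean space, and let $J,\kappa,Q$ be positive integers with $2^J>\dim V$. Let $\mathcal X$ be a finite set with $N$ elements, and assume $Q\ge J\kappa N$. For $1\le q\le Q$ and $x\in\mathcal X$, let $A_{q,x}$ be a linear map from $V$ to a Euclidean space. Suppose that, for some $K\ge2$,
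\[
|A_{q,x}f|^2\le Q^{-1}|f|^2,\qquad\sum_{x\in\mathcal X}|A_{q,x}f|^2\ge K^{-2}|f|^2,\qquad\forall f\in V.
\]
Let $X_1,\dots,X_Q$ be independent and uniform on $\mathcal X$, and set $Af=(A_{q,X_q}f)_{1\le q\le Q}$. Then, with probability at least $1-6Je^{-\kappa}$,
\[
|f|\le K^{5J}|Af|,\qquad\forall f\in V.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1. One round.} Fix a subspace $W\subset V$ of dimension $r\ge1$ and a block of $\kappa N$ consecutive trials. Let $B_{q,x}$ be the symmetric operator on $W$ with quadratic form $|A_{q,x}w|^2$. For symmetric $G\succeq0$ on $W$, put
\[
\Phi(G)=\ln\det(\mathrm{Id}+K^8G),\qquad\delta(G)=\big(6r\ln K-\Phi(G)\big)_+.
\]
For $B\succeq0$, the increment
\[
\Phi(G+B)-\Phi(G)=K^8\int_0^1\operatorname{tr}\big[(\mathrm{Id}+K^8G+uK^8B)^{-1}B\big]\,du
\]
is nonnegative, and it is nonincreasing in $G$. Adding the operators $B_{q,x}$ one at a time, and using $\sum_xB_{q,x}\succeq K^{-2}\mathrm{Id}$, we obtain
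\[
\sum_x\big(\Phi(G+B_{q,x})-\Phi(G)\big)\ge\Phi\Big(G+\sum_xB_{q,x}\Big)-\Phi(G)\ge\delta(G).
\]
The sum on the left remains at least $\delta(G)$ if each of its terms is truncated at $\delta(G)$. The truncated terms are $\delta(G)-\delta(G+B_{q,x})$. Hence
\[
\mathbb E\,\delta(G+B_{q,X_q})\le(1-1/N)\,\delta(G).
\]

Now let $G$ be the sum of the $B_{q,X_q}$ over the block. By independence, $\mathbb E\,\delta(G)\le6e^{-\kappa}r\ln K$. By Markov's inequality, $\Phi(G)\ge5r\ln K$ with probability at least $1-6e^{-\kappa}$.

Let $W'\subset W$ be spanned by the eigenvectors of $G$ with eigenvalue less than $K^{-8}$, and let $r'=\dim W'$. Since $G\preceq\mathrm{Id}$ and $K\ge2$, we have $\Phi(G)\le(r+8(r-r'))\ln K$. So, on the event above, $r'\le r/2$. By the definition of $W'$,
\begin{equation}\label{dist}
\operatorname{dist}(w,W')\le K^4|Aw|,\qquad\forall w\in W.
\end{equation}

\textbf{Step 2. Iteration.} Start from $W_0=V$ and apply Step 1 to $J$ disjoint blocks in turn, conditioning on the earlier blocks. This gives $W_{i+1}=W_i'$, where we put $\{0\}'=\{0\}$. With probability at least $1-6Je^{-\kappa}$, we reach $W_J=\{0\}$.

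Let $f\in V$ and $d_i=\operatorname{dist}(f,W_i)$. Apply \eqref{dist} to the projection of $f$ on $W_i$. Since $A$ has norm at most $1$, we get $d_{i+1}\le d_i+K^4(|Af|+d_i)$. Thus
\[
d_{i+1}+|Af|\le K^5(d_i+|Af|).
\]
As $d_0=0$ and $d_J=|f|$, the lemma follows.
\end{proof}

\subsection{Quantitative estimate along the path}
\begin{proposition}[Low-frequency estimate]\label{lowprop}
Let $\cK\subset\Omega$ be compact. There is $C>0$ such that, for all large $\mu$ and every window, the following holds outside an event of probability at most $\mu^Ce^{-\kappa}$. If $\gamma(\cS)\subset\cK$, then
\begin{equation}\label{low-est}
\|f\|\le e^{\mu^2\Lambda}\max_{t\in\cS}|\varphi(t,\gamma(t))|,\qquad\forall f\in E_\lambda.
\end{equation}
\end{proposition}
\begin{proof}
Choose compact sets $\cK',\cK''\subset\Omega$ with $\cK\subset\operatorname{int}\cK'$ and $\cK'\subset\operatorname{int}\cK''$. Let $R$ be given by Lemma \ref{holo} for $\cK''$. Outside an event of probability $\mu^Ce^{-\kappa}$, we have $|\eta_\ell(t)|_\infty\le\kappa$ for all $\ell$ and all $t\in\cS$. Since $L\kappa h_1\to0$, the inclusion $\gamma(\cS)\subset\cK$ then implies $\gamma_0(\cS)\subset\cK'$. We may therefore condition on $\gamma_0$ and assume that $\gamma_0(\cS)\subset\cK'$.

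Put $K_\ell=\exp(\kappa^{\ell+1}\mu\Lambda)$. Call a comb $\cT$ of level $\ell$ \textit{good} if $|\eta_i(t)|_\infty\le\kappa$ for all $1\le i\le\ell$ and $t\in\cT$, and if
\begin{equation}\label{good}
\|f\|\le K_\ell\max_{t\in\cT,\ z\in Z_\ell}|\varphi(t,\gamma_\ell(t)+z)|,\qquad\forall f\in E_\lambda.
\end{equation}
The first condition ensures that $\gamma_\ell(\cT)\subset\cK''$.
\medskip

\noindent\textbf{Step 1. Every comb of level $0$ is good.}

Let $t\in\cS$ and $x=\gamma_0(t)$. Apply Lemma \ref{vdm} to $\varphi(t,x+\cdot)$ on the grid $Z_0$, with $\rho=R/8$, $n=n_0$ and $\Gamma=(n_0/h_1)^{n_0}$. Each cube $x+[-\rho,\rho]^d$ with $x\in\cK'$ contains one of finitely many fixed balls. So \eqref{spec} holds on these cubes with a uniform constant. Together with Lemma \ref{holo}, this gives
\[
\|\varphi(t)\|\le e^{C\sqrt\lambda}(n_0\Gamma)^d\max_{z\in Z_0}|\varphi(t,x+z)|+2^{-n_0}e^{C\sqrt\lambda}\|\varphi(t)\|.
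\]
The last term can be absorbed because $n_0=\mu\sqrt\lambda$. Moreover, $\ln\Gamma=n_0\ln n_0+\mu\Lambda\le2\mu\Lambda$. By \eqref{decay}, we obtain \eqref{good} with the constant $e^{C\mu\Lambda}\le K_0$.
\medskip

\noindent\textbf{Step 2. From level $\ell-1$ to level $\ell$.}

Let $\cT=\cT_1\cup\dots\cup\cT_Q$ be a comb of level $\ell\ge1$, split into combs of level $\ell-1$. Condition also on $\eta_1,\dots,\eta_{\ell-1}$, and suppose that all the $\cT_q$ are good. We claim that $\cT$ is good with conditional probability at least $1-\mu^Ce^{-\kappa}$.

Only the law of $(\eta_\ell(t))_{t\in\cT}$ matters, so we may realize it as follows. Take independent standard Gaussians $w_{t,i,a}$, where $t\in\cT$, $1\le i\le d$ and $1\le a\le M$. For $x\in\mathcal X=\{1,\dots,M\}^d$, put $w_{t,x}=(w_{t,i,x_i})_{1\le i\le d}$. Take $X_1,\dots,X_Q$ independent, uniform on $\mathcal X$, and independent of $w$. Set
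\[
\eta_\ell(t)=w_{t,X_q}\qquad\text{for }t\in\cT_q.
\]
These vectors are independent standard Gaussians, in agreement with Lemma \ref{split}. Outside an event of probability $\mu^Ce^{-\kappa}$,
\begin{equation}\label{sep}
|w_{t,i,a}|\le\kappa,\qquad|w_{t,i,a}-w_{t,i,a'}|\ge e^{-\kappa}\quad(a\ne a').
\end{equation}
We condition on $w$ and assume \eqref{sep}.

Fix $t\in\cT$. The set $\{h_\ell w_{t,x}+z:x\in\mathcal X,\ z\in Z_\ell\}$ is a tensor grid in $[-\rho,\rho]^d$, where $\rho=(\kappa+1)h_\ell$. On each axis it has $n=Mn_\ell$ nodes, grouped in $M$ clusters. By \eqref{rel} and \eqref{sep}, nodes in different clusters are at distance at least $e^{-\kappa}h_\ell/2$. If $\ell<L$, nodes in the same cluster are at distance at least $h_{\ell+1}/n_\ell$. If $\ell=L$, each cluster is a single node.

In the product defining $\Gamma$, each node of another cluster thus contributes at most $4(\kappa+1)e^\kappa\le e^{2\kappa}$. Each node of the same cluster contributes at most $2\rho n_\ell/h_{\ell+1}\le1/h_{\ell+1}$, and $h_{\ell+1}^{-n_\ell}=e^{\mu\Lambda}$. So we may take $\ln\Gamma=\mu\Lambda+2\kappa Mn_\ell$. Since $2\kappa Mn_\ell\le2\kappa^{L+2}\mu^L\le\Lambda$, it follows that
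\[
(n\Gamma)^d\le e^{2d\mu\Lambda}.
\]
Next, $4\rho/R\le h_\ell^{1/2}$ and $h_\ell^{n_\ell}=e^{-\Lambda}$. By Lemma \ref{holo}, the remainder in \eqref{vdm-est} for the function $\varphi(t,\gamma_{\ell-1}(t)+\cdot)$ is at most
\[
4^de^{-M\Lambda/2}e^{C\sqrt\lambda}\|f\|\le\frac{\|f\|}{2K_{\ell-1}}.
\]
Here we used $\ln K_{\ell-1}\le M\Lambda/\kappa$. Now $Z_{\ell-1}\subset[-\rho,\rho]^d$ and $\cT_q$ is good. Inserting \eqref{vdm-est} in \eqref{good} and absorbing the remainder, we find, for every $q$,
\begin{equation}\label{menu}
\|f\|\le2K_{\ell-1}e^{2d\mu\Lambda}\max_{x\in\mathcal X}\ \max_{t\in\cT_q,\ z\in Z_\ell}\big|\varphi(t,\gamma_{\ell-1}(t)+h_\ell w_{t,x}+z)\big|.
\end{equation}

On $V=E_\lambda$, define
\[
A_{q,x}f=e^{-\Lambda}\Big(\varphi\big(t,\gamma_{\ell-1}(t)+h_\ell w_{t,x}+z\big)\Big)_{t\in\cT_q,\ z\in Z_\ell}.
\]
This vector has at most $\mu^C$ entries, so \eqref{sup} gives the upper bound required in Lemma \ref{select}. By \eqref{menu}, the lower bound holds with $K=K_{\ell-1}^2$. By \eqref{weyl}, we can take $J\le C\ln\mu$. Then $10J\le\kappa$ and $Q\ge J\kappa M^d$. The lemma yields, with probability at least $1-6Je^{-\kappa}$,
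\[
\|f\|\le K_{\ell-1}^{10J}|Af|\le K_{\ell-1}^{\kappa}\max_{t\in\cT,\ z\in Z_\ell}|\varphi(t,\gamma_\ell(t)+z)|,\qquad\forall f\in E_\lambda.
\]
Since $K_{\ell-1}^\kappa=K_\ell$, and $|\eta_\ell(t)|_\infty\le\kappa$ by \eqref{sep}, the claim is proved.
\medskip

\noindent\textbf{Step 3. Conclusion.}

There are at most $(L+1)Q^L\le\mu^C$ combs. If one of them is not good, then one of the lowest such level is made up of good combs. By Steps 1 and 2, this has probability at most $\mu^Ce^{-\kappa}$. Otherwise $\cS$ is good. Since $Z_L=\{0\}$ and $K_L\le e^{\mu^2\Lambda}$, this gives \eqref{low-est}.
\end{proof}

\section{Proof of null controllability; Theorem \ref{main}}\label{proof}
Set
\[
\theta_*=1-\frac{\beta_*}2=\frac{d+2}{2\sigma+2}\in\Big(\frac12,1\Big),\qquad\text{so that}\qquad\frac{\theta_*}{1-\theta_*}=\frac{d+2}{2\sigma-d}.
\]
In this section the frequency cutoff is denoted by $\nu$.
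\medskip

\noindent\textbf{Step 1. An almost sure estimate on all short intervals.}

Fix a compact set $\cK\subset\Omega$ and $\theta\in(\theta_*,1)$. We claim that almost surely, for all large $\nu$ and every interval $I=[t_0,t_1]\subset[0,T]$ with $|I|=\nu^{\theta-1}$ and $\gamma(I)\subset\cK$,
\begin{equation}\label{as}
\|f\|\le e^{2\nu^\theta}\max_{t\in I}|\varphi(t,\gamma(t))|,\qquad\forall f\in E_\nu,\quad\varphi(t)=e^{(t_1-t)\Delta}f.
\end{equation}

Choose $\beta\in(0,\beta_*)$ with $1-\beta/2<\theta$, and then $L$ with $(2-\beta)L+2<(2L-2)\theta$. For each $\mu$, consider the windows with $t_*\in(2\pi/P_0)\mathbb Z$. There are at most $\mu^C$ of them, and $\sum_\mu\mu^Ce^{-\ln^2\mu}<\infty$. By the Borel--Cantelli lemma, almost surely the conclusion of Proposition \ref{lowprop} holds for all these windows and all large $\mu$.

Given a large $\nu$, let $\mu$ be the least integer with $\mu^{2L-2}\ge\nu$. Then $\mu^2\Lambda\le\nu^\theta$ and $4\pi/P_0\le4\pi\nu^{-\beta/2}\le|I|$. So $I$ contains one of these windows, say $[t_*,t^*]$. Apply \eqref{low-est} to $\varphi(t^*)$, and use $\|f\|\le e^{\nu|I|}\|\varphi(t^*)\|$. This proves \eqref{as}.

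We now fix a realization $\gamma\in C^{0,\alpha}([0,T])$, $\alpha\in(0,1]$, for which the claim holds for all rational $\theta\in(\theta_*,1)$ and all $\cK$ in a countable exhaustion of $\Omega$. Almost every realization is of this kind. From here on, constants may depend on $\gamma$.
\medskip

\noindent\textbf{Step 2. Control of the low modes by a smooth function.}

Let $I$ and $f$ be as in \eqref{as}, and put $F(t)=\varphi(t,\gamma(t))$. By \eqref{sup}, Lemma \ref{holo} and Cauchy's estimates, and because $\theta>1/2$,
\[
|F(t)-F(t')|\le e^{\nu^\theta}|t-t'|^\alpha\|f\|,\qquad t,t'\in I,
\]
for large $\nu$. Fix a nonnegative $\chi\in C_c^\infty(0,1)$ with integral $1$. Let $r=e^{-4\nu^\theta/\alpha}$, and define $\chi_a(t)=r^{-1}\chi((t-a)/r)$ whenever $[a,a+r]\subset I$. Choosing $[a,a+r]$ to contain a maximum point of $|F|$, we deduce from \eqref{as} that
\begin{equation}\label{bump}
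\sup_a\Big|\int_I\chi_aF\,dt\Big|\ge\big(e^{-2\nu^\theta}-e^{-3\nu^\theta}\big)\|f\|\ge\tfrac12e^{-2\nu^\theta}\|f\|.
\end{equation}

Let $\mathcal V$ be the convex hull of the functions $\pm\chi_a$. Let $\mathcal Lv=\Pi_\nu y(t_1)$, where $y$ solves \eqref{sys} with $y_0=0$. By \eqref{dual}, $\langle\mathcal Lv,f\rangle=\int_IvF\,dt$. So \eqref{bump} bounds from below the support function of the convex set $\mathcal L\mathcal V\subset E_\nu$. As $E_\nu$ is finite-dimensional, this set contains the closed ball of radius $\frac13e^{-2\nu^\theta}$ centered at $0$.

Consequently, for each $y_0\in\cH$ there is $v\in3e^{2\nu^\theta}\|\Pi_\nu y_0\|\,\mathcal V$ with $\mathcal Lv=-\Pi_\nu e^{|I|\Delta}y_0$. This control is smooth and has compact support in $(t_0,t_1)$. Using $\|\Pi_\nu y_0\|\le\nu^{d/2}\|y_0\|_\cH$ and \eqref{sup}, we obtain for large $\nu$
\begin{equation}\label{one}
\Pi_\nu y(t_1)=0,\qquad\|y(t_1)\|_\cH\le e^{3\nu^\theta}\|y_0\|_\cH,\qquad\|v\|_{C^n(I)}\le e^{C_n\nu^\theta}\|y_0\|_\cH\quad(n\ge0).
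\end{equation}

\noindent\textbf{Step 3. Time iteration.}

This step follows the scheme of \cite{LR}. Given $p$ as in the theorem, choose rationals $\theta_*<\theta<\theta'<1$ with $\theta/(1-\theta')\le p$. Let $I=[t_0,t_1]$ now be any interval with $\gamma(I)\subset\cK$. Put
\[
\nu_k=2^kC_*|I|^{-1/(1-\theta')},\qquad T_0=t_0,\qquad T_{k+1}=T_k+\nu_k^{\theta-1}+\nu_k^{\theta'-1}.
\]
Choose $C_*$ large, independently of $I$, so that $T_\infty=\lim T_k\le t_1$ and Step 2 applies to every $\nu_k$.

On $[T_k,T_k+\nu_k^{\theta-1}]$ use the control of Step 2 with $\nu=\nu_k$. On the rest of $[T_k,T_{k+1}]$ set $v=0$. Only modes above $\nu_k$ are present during this second phase. So, after enlarging $C_*$,
\[
\|y(T_{k+1})\|_\cH\le e^{3\nu_k^\theta-\nu_k^{\theta'}}\|y(T_k)\|_\cH\le e^{-\nu_k^{\theta'}/2}\|y(T_k)\|_\cH.
\]
By \eqref{one}, it follows that
\[
\|v\|_{C^n([T_k,T_{k+1}])}\le\exp\big(C_n\nu_k^\theta-\tfrac12\nu_{k-1}^{\theta'}\big)\|y_0\|_\cH,\qquad k\ge1.
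\]
For each $n$, the right side tends to $0$ as $k\to\infty$. Hence $v$, extended by zero after $T_\infty$, is smooth on $I$. By continuity $y(T_\infty)=0$, and so $y(t_1)=0$.

For $n=0$ and $C_*$ large, the last bound is at most $\|y_0\|_\cH$. On $[T_0,T_1]$ we have $|v|\le e^{C\nu_0^\theta}\|y_0\|_\cH$, and $\nu_0^\theta\le C|I|^{-p}$. This proves \eqref{cost}.\hfill$\square$

\begin{remark}
By \eqref{dual}, the same paths serve for a moving sensor. Every solution $\varphi$ of the backward heat equation with Dirichlet conditions and $\varphi(t_1)\in\bigcup_\lambda E_\lambda$ satisfies
\[
\|\varphi(t_0)\|\le e^{C|I|^{-p}}\int_I|\varphi(t,\gamma(t))|\,dt.
\]
\end{remark}

\begin{appendices}
\section{Proof of the obstructions; Theorem \ref{neg}}\label{appA}
We compare the number of low modes with the number of degrees of freedom of a Gevrey signal. A comparison of a similar kind, based on $\varepsilon$-entropy, was used for the Euler equations by Shirikyan \cite{Sh}.

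Let $I=[t_0,t_1]$ and $\tau=|I|$. The map from the controls to $y(t_1)$, for $y_0=0$, is bounded from $L^1(I)^m$ to $\cH$. Apply the closed graph theorem on the quotient of $L^1(I)^m$ by its kernel. This shows that null controllability on $I$ implies $\cC(I)<\infty$. In that case, \eqref{dual} with $y_0=\varphi(t_0)$ gives
\begin{equation}\label{obs}
e^{-\lambda\tau}\|f\|\le\|\varphi(t_0)\|\le\cC(I)\max_{1\le i\le m}\max_{t\in I}|\varphi(t,\gamma^i(t))|,\qquad\forall f\in E_\lambda,
\end{equation}
where $\varphi(t)=e^{(t_1-t)\Delta}f$.
\medskip

\noindent\textbf{Step 1. A lower bound for the cost.}

Let $R$ be given by Lemma \ref{holo} for the union of the paths, and let $B$ be a common constant in \eqref{gev}. For an integer $k\ge1$, put
\[
r=\min\Big\{\tau,\frac R{16B}k^{1-s}\Big\}.
\]
Cover $I$ by $\lceil2\tau/r\rceil$ intervals $[a-r/4,a+r/4]$ with centers $a\in I$. Fix one center $a$ and one path $\gamma=\gamma^i$. Let $\mathsf p$ be the Taylor polynomial of $\gamma$ at $a$ of degree $k-1$. For $n\le k$ we have $(Br)^nn!^{s-1}\le(R/16)^n$. Therefore
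\[
\begin{aligned}
|\mathsf p(t)-\gamma(a)|&\le R/4&&\text{for }t\in\mathbb C,\ |t-a|\le r,\\
|\gamma(t)-\mathsf p(t)|&\le4^{-k}R/4&&\text{for }t\in I,\ |t-a|\le r.
\end{aligned}
\]

Let $f\in E_\lambda$ with $\|f\|=1$. For complex $t$ with $|t-a|\le r$, we have $\|\varphi(t)\|\le e^{\lambda\tau}$. By Lemma \ref{holo}, the function $g(t)=\varphi(t,\mathsf p(t))$ is holomorphic on this disc and bounded by $e^{C\sqrt\lambda+\lambda\tau}$. If its first $k$ Taylor coefficients at $a$ vanish, the Schwarz lemma gives
\[
|g(t)|\le4^{-k}e^{C\sqrt\lambda+\lambda\tau}\qquad\text{for }|t-a|\le r/4.
\]
By Cauchy's estimates in the space variable, $|\varphi(t,\gamma(t))-g(t)|$ obeys a bound of the same form for $t\in I$ with $|t-a|\le r/4$.

The vanishing of these coefficients, for all centers and all paths, amounts to
\[
mk\lceil2\tau/r\rceil\le C(k+\tau k^s)
\]
real linear conditions on $f$. If this number is less than $\dim E_\lambda$, some unit vector $f$ satisfies them all. By \eqref{weyl} and \eqref{obs}, there are constants $C_1,C_2$, independent of $I$, $k$ and $\lambda\ge\lambda_1$, such that
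\begin{equation}\label{lower}
C_2(k+\tau k^s)\le\lambda^{d/2}\quad\Longrightarrow\quad\cC(I)\ge\exp\big(k-C_1\lambda\tau-C_1\sqrt\lambda\big).
\end{equation}

\noindent\textbf{Step 2. Choice of $k$ and $\lambda$.}

(i) Let $s<d/2$. Choose $b\in(2s/d,1)$ and $\lambda=k^b$. For fixed $\tau$ and large $k$, the hypothesis of \eqref{lower} holds. The lower bound tends to infinity with $k$. Hence $\cC(I)=\infty$.

In the two remaining cases take $\lambda=k/(2C_1\tau)$. Since $d\ge2$, we have $\lambda\ge\lambda_1$ and $C_2k\le\lambda^{d/2}/2$ for all $k\ge1$, provided $\tau$ is small. So \eqref{lower} gives, for some $c_0>0$,
\begin{equation}\label{lower2}
k^{s-d/2}\le c_0\,\tau^{-1-d/2}\quad\Longrightarrow\quad\cC(I)\ge\exp\big(k/2-C\sqrt{k/\tau}\big).
\end{equation}

(ii) Let $s=d/2$. For small $\tau$, the hypothesis of \eqref{lower2} holds for every $k$. Letting $k\to\infty$ gives $\cC(I)=\infty$.

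(iii) Let $d/2<s<d+1$. Take the largest $k$ allowed in \eqref{lower2}. It is comparable to $\tau^{-(d+2)/(2s-d)}$. Since $s<d+1$, we have $k\tau\to\infty$ as $\tau\to0$. Hence $\cC(I)\ge e^{k/4}$ for small $\tau$.\hfill$\square$

\section{Proof of the sharp threshold; Corollary \ref{cor}}\label{appB}
We first check the regularity of \eqref{xi}. Almost surely, $|\zeta_k|\le Ck$ for all $k$, with a random constant $C$. The inequality $x^ne^{-x/(2s)}\le(2s)^nn!$ at $x=k^{1/s}$, raised to the power $s$, gives $k^ne^{-k^{1/s}/2}\le(2s)^{sn}n!^s$. Therefore
\[
\sup|\xi^{(n)}|\le C(2s)^{sn}n!^s\sum_{k\ge1}ke^{-k^{1/s}/2},\qquad n\ge0,
\]
and $\xi\in G^s$.

If $s\le d/2$, parts (i) and (ii) of Theorem \ref{neg} exclude null controllability on short intervals.

Let $s>d/2$, and let $\gamma_*:[0,T]\to\Omega$ be of class $G^s$. Choose a realization of $\xi$ that belongs to $G^s$ and for which Theorem \ref{main} holds with $\varepsilon=1/j$ for all $j\ge1$. For large $j$, the path $\gamma_*+\xi/j$ is of class $G^s$ and stays in a compact subset of $\Omega$. It therefore gives null controllability on every subinterval. These paths converge to $\gamma_*$ in $C^\infty$.

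Finally, let $d/2<s\le d$. For these paths, \eqref{cost} bounds the upper limit in \eqref{sharp} by $(d+2)/(2s-d)$. For every $G^s$ path, Theorem \ref{neg}\,(iii) bounds the lower limit from below by the same number.\hfill$\square$
\end{appendices}

\end{document}
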